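\documentclass[a4paper,oneside,reqno,10pt]{amsart}
\usepackage{amsfonts,amssymb,amsthm,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ind}[1]{\mathbf{1}_{#1}}

\title[Best constants for discrete spherical maximal functions]
{The best constants for the discrete spherical and Hardy--Littlewood maximal functions in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $p\in(1,\infty)$ we prove that the $\ell^p(\ZZ^d)$ norms of the full discrete spherical maximal function, and of the discrete Hardy--Littlewood maximal function over Euclidean balls, converge to $2^{1/p}p/(p-1)$ as $d\to\infty$. In particular the best constant in Stein's $\ell^2$ question tends to $2\sqrt2$. The proof rests on an exact representation of discrete Gaussians as averages of martingales, which also shows that their maximal function has norm $p/(p-1)$ in every dimension. We further prove that the constant in the sampling principle of Magyar, Stein and Wainger grows exponentially with $d$ for every $p\in(1,\infty)\setminus\{2\}$, and for maximal functions also when $p=2$.
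\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivations and statement of the main results}
For $\lambda\in\NN_0:=\NN\cup\{0\}$ let $A_\lambda f(x)$ and $M_\lambda f(x)$ be the averages of $f(x-y)$ over
\[
\{y\in\ZZ^d:|y|^2=\lambda\}\qquad\text{and}\qquad\{y\in\ZZ^d:|y|^2\le\lambda\},
\]
respectively. Whenever spheres are involved we assume $d\ge5$. Following \cite{MSzW}, we write
\[
\mathcal C(p,\sqrt\NN,S^{d-1}),\qquad \mathcal C(p,\mathbb D_{\ge1},S^{d-1}),\qquad \mathcal C(p,\RR_+,B^2(d))
\]
for the $\ell^p(\ZZ^d)$ norms of the maximal operators $\sup_{\lambda\in\NN}|A_\lambda f|$, $\sup_{n\in\NN_0}|A_{4^n}f|$ and $\sup_{\lambda\in\NN_0}|M_\lambda f|$. By the theorem of Magyar, Stein and Wainger \cite{MSW}, the first of them is finite exactly when $p>d/(d-2)$.

Mirek, Szarek and Wr\'obel \cite{MSzW} set out to understand how these best constants behave as $d\to\infty$, and proved that the dyadic one stays bounded for $p\ge2$. Their motivation was Stein's question whether $\mathcal C(2,\RR_+,B^2(d))$ is bounded in $d$. Our main result determines the asymptotic behavior exactly. Throughout, $p':=p/(p-1)$.

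\begin{theorem}\label{thm:main}
For every $p\in(1,\infty)$ we have
\begin{gather}
\lim_{d\to\infty}\mathcal C(p,\sqrt\NN,S^{d-1})=\lim_{d\to\infty}\mathcal C(p,\RR_+,B^2(d))=2^{1/p}p',\label{eq:full}\\
\lim_{d\to\infty}\mathcal C(p,\mathbb D_{\ge1},S^{d-1})=\big(1+(p')^p\big)^{1/p}.\label{eq:dyadic}
\end{gather}
Each of the two spherical constants is at least its limit for every $d\ge5$. There are $d_p,\delta_p>0$ such that it exceeds its limit by $O_p(d^{-\delta_p})$ for $d\ge d_p$.
\end{theorem}

For $p=2$ the limits are $2\sqrt2$ and $\sqrt5$. We make some comments.

\begin{enumerate}[label*={\arabic*}.]
\item Stein's question was first answered for dyadic radii \cite{BMSW} and for small radii \cite{NW}. It was recently settled by Hormozi, Niksi\'nski and Wr\'obel \cite{HNW}; see also Jin and Su \cite{JS}. These are the results closest to ours. They give dimension-free bounds for balls when $p>1$ and, in \cite{HNW}, for spheres when $p\ge2$, with unspecified constants. The range $p<2$ for spheres is left open in \cite{HNW}.

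\item Theorem \ref{thm:main}, together with the bounds in fixed dimension, contains these dimension-free estimates. Its proof does not use them.

\item The number $p'$ is the constant of Doob's inequality. The factor $2^{1/p}$ is arithmetic. Since $|y|^2\equiv y_1+\dots+y_d\pmod2$, a function supported on the even points of $\ZZ^d$ is seen from the even points through even $\lambda$, and once more from the odd points through odd $\lambda$. The theorem says that no other congruence, and no effect of the singularity of the spheres, survives in the limit.

\item It is asked in \cite{MSzW} whether the spherical constants decrease with $d$. We do not settle this, but Theorem \ref{thm:main} shows that they converge to their infimum, as monotonicity would require. We also leave open whether the weak type $(1,1)$ constants of the discrete balls are bounded.
\end{enumerate}

The constant $p'$ enters through the discrete Gaussians. For $a>0$ let
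\[
\vartheta(a):=\sum_{k\in\ZZ}e^{-ak^2},\qquad g_a(x):=\vartheta(a)^{-d}e^{-a|x|^2},\qquad G_af:=g_a*f .
\]
Dimension-free bounds for $\sup_a|G_af|$ were obtained in \cite{MSzW2}. The operators $G_a$ do not form a semigroup. Nevertheless the norm can be computed.

\begin{theorem}\label{thm:gauss}
For every $d\in\NN$ and $p\in(1,\infty)$, the operator $f\mapsto\sup_{a>0}|G_af|$ has norm exactly $p'$ on $\ell^p(\ZZ^d)$.
\end{theorem}

\subsection{Comparison with the continuous setting}
On $\RR^d$, dimension-free bounds for Euclidean balls are due to Stein \cite{Ste}, see also \cite{StStr}. High-dimensional limits of continuous maximal constants are studied in \cite{CW}. Madrid \cite{Mad} recently showed that the centered maximal operator on the line has norm $p'$, by realizing conditional expectations at selected radii. Our lower bounds use the same idea.

The usual passage from $\RR^d$ to $\ZZ^d$ is the sampling principle \cite[Section 2]{MSW}. A multiplier $m\in C_c^\infty((-1/2,1/2)^d)$ defines an operator $T_m$ on $\RR^d$ and, after periodization, an operator $T_m^{\rm dis}$ on $\ZZ^d$. Let $\mathcal S(p,d)$ be the best constant in
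\[
\|T_m^{\rm dis}\|_{\ell^p\to\ell^p}\le\mathcal S(p,d)\,\|T_m\|_{L^p\to L^p}.
\]
Let $\mathcal S_{\max}(d)$ be the corresponding constant for $p=2$ and maximal functions of finitely many such multipliers, that is, for $m$ with values in $\ell^\infty_N$, with $N$ arbitrary. The proof in \cite{MSW} bounds both constants by $C^d$, and it is asked there whether the dependence on $d$ can be removed. Kovrizhkin \cite{Kov} and Tao \cite{Tao} showed that it cannot for $p$ near $1$ or $\infty$. In \cite{MSzW} the same is expected for all $p\ne2$, and exponential growth is expected for non-Hilbert norms when $p=2$. We confirm both expectations.

\begin{theorem}\label{thm:sampling}
For every $p\in(1,\infty)\setminus\{2\}$ there is $c_p>0$ such that $\mathcal S(p,d)\ge e^{c_pd}$ for all large $d$. There is also $c>0$ such that $\mathcal S_{\max}(d)\ge e^{cd}$ for all large $d$.
\end{theorem}

\subsection{Overview of the methods and proofs}
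The upper bounds in Theorem \ref{thm:main} follow from a bound for each parity.

\begin{theorem}\label{thm:parity}
For every $p\in(1,\infty)$ there are $d_p,\delta_p,C_p>0$ such that for $d\ge d_p$ and $\iota\in\{0,1\}$,
\[
\Big\|\sup_{\lambda\in2\NN_0+\iota}|A_\lambda f|\Big\|_p\le\big(p'+C_pd^{-\delta_p}\big)\|f\|_p .
\]
\end{theorem}

Indeed, $M_\lambda$ is a convex combination of $A_0,\dots,A_\lambda$, and $\max(u,v)^p\le u^p+v^p$ for $u,v\ge0$. This gives the upper bounds in \eqref{eq:full}. For \eqref{eq:dyadic} one notes that $1$ is the only odd power of $4$ and that $A_1$ is a contraction.

In Section \ref{sec:mart} we write the whole family $(G_a)_{a>0}$ as an average of random families, to each of which Rota's martingale argument \cite{Rota} applies. The starting point is Jacobi's triple product. This formula is also used in \cite{HNW}, and its reading in terms of Bernoulli variables is known in statistics, see \cite{Kemp}. What we add is a coupling that is monotone in $a$.

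In Section \ref{sec:large} we show that for large $\lambda$ the operator $A_\lambda$ is close, in the maximal $\ell^p$ norm, to a Gaussian restricted to one parity class. We use the circle method as in \cite{MSW,MSzW}. The comparison of spheres with discrete Gaussians at a saddle point is the main idea of \cite{HNW}, where linear combinations of Gaussians are used for $\lambda\le d^4$. For a sharp constant we need a single Gaussian, with coefficient one, and all large $\lambda$. We obtain this by interpolating under the integral sign of the circle method: every integrand is dominated pointwise by a Gaussian, and is small on $\ell^2$.

In Section \ref{sec:small} the small radii, where $A_\lambda$ is close to $A_1^\lambda$, are placed in the same martingale as the large ones. Section \ref{sec:lower} contains the lower bounds. Theorem \ref{thm:sampling} is proved in Section \ref{sec:sampling}, which is independent of the rest.

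\section{Notation}
\begin{enumerate}[label*={\arabic*}.]
\item The letters $c,C$ denote positive absolute constants that may change from line to line. The constants in $\lesssim$, $\simeq$ and $O(\cdot)$ are absolute unless a subscript indicates otherwise.

\item We write $e(x):=e^{2\pi ix}$, $\|\eta\|:=\operatorname{dist}(\eta,\ZZ)$ for $\eta\in\RR$, and $\|f\|_p:=\|f\|_{\ell^p(\ZZ^d)}$. The multiplier of a convolution operator $R$ is $\widehat R$. The \emph{maximal $\ell^p$ norm} of a family $(R_j)$ is the $\ell^p(\ZZ^d)$ norm of the operator $f\mapsto\sup_j|R_jf|$. By Plancherel's theorem,
\begin{equation}\label{eq:square}
\big\|\sup_j|R_jf|\big\|_2^2\le\Big(\sup_{\xi\in\TT^d}\sum_j|\widehat R_j(\xi)|^2\Big)\|f\|_2^2 .
\end{equation}

\item Put $s(x):=x_1+\dots+x_d$ and $Jf(x):=(-1)^{s(x)}f(x)$. If $R$ has kernel $r$, then
\[
R^{[\lambda]}:=R+(-1)^\lambda JRJ
\]
has kernel $2r(x)\ind{s(x)\equiv\lambda\ (\mathrm{mod}\ 2)}$.

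\item We write $T:=A_1$ for the transition operator of the simple random walk. It satisfies $TJ=-JT$ and $1-\widehat T(\xi)=\frac2d\sum_i\sin^2(\pi\xi_i)$.
\end{enumerate}

\section{Discrete Gaussians as averages of martingales}\label{sec:mart}

We need Rota's argument in a form that allows conditioning on a subgroup.

\begin{lemma}\label{lem:rota}
Let $\Gamma$ be a subgroup of $\ZZ^d$. Let $W_1,\dots,W_m$ be independent random vectors in $\ZZ^d$, each taking finitely many values. For $0\le n\le m$ let $\beta_n$ be the law of $W_1+\dots+W_n$, and put
\[
\rho_n(x):=\ind{\Gamma}(x)\sum_{y:\,\beta_n(y)>0}\frac{\beta_n(y)\beta_n(y+x)}{\beta_n(y+\Gamma)} .
\]
Then $\|\max_n|\rho_n*f|\|_p\le p'\|f\|_p$ for $p\in(1,\infty)$.
\end{lemma}

\begin{proof}
The operators act on each coset of $\Gamma$ separately, so we may assume $f\in\ell^p(\Gamma)$. Take the product of $\Gamma$, with counting measure, and the probability space carrying the $W_n$. Let $X$ be the first coordinate and $Y_n:=X+W_1+\dots+W_n$. The $\sigma$-algebras $\mathcal F_n:=\sigma(Y_n,W_{n+1},\dots,W_m)$ decrease, and their atoms have finite measure. We have $\EE[f(X)\mid\mathcal F_n]=h_n(Y_n)$, where
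\[
h_n(z):=\frac1{\beta_n(z+\Gamma)}\sum_{x'\in\Gamma}\beta_n(z-x')f(x').
\]
Also $\EE[h_n(Y_n)\mid X=x]=\sum_y\beta_n(y)h_n(x+y)=\rho_n*f(x)$. Hence
\[
\max_n|\rho_n*f|(X)\le\EE\big[\max_n|h_n(Y_n)|\ \big|\ X\big],
\]
and Doob's inequality finishes the proof.
\end{proof}

Jacobi's triple product formula states that
\[
\sum_{k\in\ZZ}r^{k^2}e(k\eta)=\prod_{n\ge1}(1-r^{2n})\big(1+2r^{2n-1}\cos2\pi\eta+r^{4n-2}\big),\qquad 0<r<1 .
\]
We take $r=e^{-a}$ and divide by the value at $\eta=0$. This gives
\begin{equation}\label{eq:jacobi}
\widehat G_a(\xi)=\prod_{i=1}^d\prod_{n\ge1}\big(1-\pi_n(a)+\pi_n(a)\cos^2(\pi\xi_i)\big),\qquad
\pi_n(a):=\frac1{\cosh^2((n-\frac12)a)} .
\end{equation}
The numbers $\pi_n(a)$ lie in $(0,1)$, are summable in $n$, and increase as $a$ decreases. Let $u_{i,n}$, for $1\le i\le d$ and $n\in\NN$, be independent and uniform on $[0,1]$, and put
\[
\omega(a):=\{(i,n):u_{i,n}\le\pi_n(a)\}.
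\]
These random sets are almost surely finite, and they grow as $a$ decreases.

For a finite set $\omega$ let $\beta^\omega$ be the law of $\sum_{(i,n)\in\omega}b_{i,n}e_i$. Here $e_1,\dots,e_d$ is the standard basis, and the $b_{i,n}$ are independent and uniform on $\{0,1\}$. Put $\tilde\beta^\omega(x):=\beta^\omega(-x)$. The multiplier of $\beta^\omega*\tilde\beta^\omega$ is $\prod_{(i,n)\in\omega}\cos^2(\pi\xi_i)$. Thus \eqref{eq:jacobi} says that
\begin{equation}\label{eq:mixture}
g_a=\EE\big[\beta^{\omega(a)}*\tilde\beta^{\omega(a)}\big],\qquad
\PP[\omega(a)=\emptyset]=\widehat G_a(\tfrac12,\dots,\tfrac12).
\end{equation}

\begin{proposition}\label{prop:doob}
Let $d\in\NN$ and $p\in(1,\infty)$. Then
\begin{equation}\label{eq:gaussmax}
\big\|\sup_{a>0}|G_af|\big\|_p\le p'\|f\|_p .
\end{equation}
Moreover, for $K\in\NN$ and $a_*>0$ the operator
\[
\mathcal Rf:=\max\Big\{\max_{0\le k\le K}|T^{2k}f|,\ \sup_{0<a\le a_*}|T^{2K}G_a^{[0]}f|\Big\}
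\]
has norm at most $p'+\widehat G_{a_*}(\frac12,\dots,\frac12)$ on $\ell^p(\ZZ^d)$.
\end{proposition}

\begin{proof}
By continuity and monotone convergence it is enough to consider finitely many parameters $a_1>a_2>\cdots$. Fix the variables $u_{i,n}$. The sets $\omega(a_l)$ increase with $l$, so the measures $\beta^{\omega(a_l)}$ are the laws of partial sums of independent vectors. Lemma \ref{lem:rota} with $\Gamma=\ZZ^d$ bounds the maximal $\ell^p$ norm of the kernels $\beta^{\omega(a_l)}*\tilde\beta^{\omega(a_l)}$ by $p'$. Now \eqref{eq:gaussmax} follows from \eqref{eq:mixture} and Minkowski's inequality.

For the second statement take $\Gamma:=\{x:s(x)\text{ is even}\}$. Let the first $K$ vectors be steps of the simple random walk, and continue with the increments used above. For $k\le K$ the law $\beta_k$ is symmetric and is carried by one coset of $\Gamma$. Hence $\rho_k$ is the kernel of $T^{2k}$.

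If $\omega(a_l)\ne\emptyset$, then $\beta_{K+l}$ gives mass $1/2$ to each coset, and so
\[
\rho_{K+l}=\rho_K*\big(2\cdot\ind\Gamma\cdot(\beta^{\omega(a_l)}*\tilde\beta^{\omega(a_l)})\big).
\]
If $\omega(a_l)=\emptyset$, the left side is $\rho_K$ and the right side is $2\rho_K$. Therefore
\[
T^{2K}G_{a_l}^{[0]}f=\EE[\rho_{K+l}*f]+\PP[\omega(a_l)=\emptyset]\,T^{2K}f .
\]
The last probability is at most $\PP[\omega(a_*)=\emptyset]$. We conclude as before.
\end{proof}

\section{Proof of Theorem \ref{thm:parity}: large-scale estimate}\label{sec:large}

Let $Z$ be a random integer with $\PP[Z=k]=e^{-ak^2}/\vartheta(a)$. Its variance $\sigma^2$ decreases continuously from $\infty$ to $0$ as $a$ increases. To $a$ we attach the quantities
\[
H:=\max(1,\sigma),\quad\gamma:=\min(1,\sigma^2),\quad\nu:=d\sigma^2,\quad\kappa:=d\gamma=\min(\nu,d),\quad\tau:=\frac1{H^2\sqrt\kappa}=\frac{\sqrt\kappa}\nu .
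\]
We have $a\simeq\sigma^{-2}$ if $\sigma\ge1$, and $e^{-a}\simeq\sigma^2$ if $\sigma\le1$. Furthermore,
\begin{equation}\label{eq:moments}
\EE Z^{2m}\simeq\gamma H^{2m}\quad(m=1,2,3),\qquad\operatorname{Var}(Z^2)\simeq\gamma H^4 .
\end{equation}
Indeed, each ratio is continuous in $a$ and has a positive limit at the relevant ends of $(0,\infty)$. So under $g_a$ the variable $|x|^2$ has mean $\nu$ and standard deviation $\simeq1/\tau$.

We only use a discrete set of parameters, whose means are about one standard deviation apart. Put
\[
\nu_1:=1,\qquad\nu_{j+1}:=\nu_j\big(1+\min(\nu_j,d)^{-1/2}\big).
\]
Let $a_j$ be the parameter with $\nu=\nu_j$, and index the other quantities accordingly. Then $\nu_{j+1}-\nu_j=1/\tau_j\le\nu_j$, and
\begin{equation}\label{eq:count}
\#\{j:R\le\nu_j\le2R\}\lesssim\min(R,d)^{1/2},\qquad R\ge1 .
\end{equation}
For $\lambda\in[\nu_j,\nu_{j+1})$ put $a(\lambda):=a_j$. The goal of this section is the following result.

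\begin{proposition}\label{prop:large}
For every $p\in(1,\infty)$ there are $\delta\in(0,1]$ and $\Lambda_p$ such that for $\Lambda_p\le\Lambda\le d$,
\begin{align}
\Big\|\sup_{\lambda\ge\Lambda}\big|\big(A_\lambda-G_{a(\lambda)}^{[\lambda]}\big)f\big|\Big\|_p&\lesssim_p\Lambda^{-\delta}\|f\|_p,\label{eq:large1}\\
\Big\|\sup_{\lambda\ge\Lambda}\big|(I-T)G_{a(\lambda)}f\big|\Big\|_p&\lesssim_p\Lambda^{-\delta}\|f\|_p .\label{eq:large2}
\end{align}
\end{proposition}

\subsection{Some preparatory estimates}
Let $U_{a,t}$ be convolution with $g_a(x)e^{-it|x|^2}$. Its multiplier is
\[
\widehat U_{a,t}(\xi)=\prod_{i=1}^d\phi(t,\xi_i),\qquad\phi(t,\eta):=\EE\big[e^{-itZ^2}e(\eta Z)\big].
\]
Put $y(\eta):=\gamma\min(1,H^2\|\eta\|^2)$.

\begin{lemma}\label{lem:gap}
For $|t|\le\pi/2$ and $\eta\in\RR$ we have
\[
|\phi(t,\eta)|\le\exp\big(-c\gamma\min(1,H^4t^2)-cy(\eta)\big).
\]
\end{lemma}

\begin{proof}
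Let $\psi(k):=-tk^2+2\pi\eta k$, $D:=1-|\phi(t,\eta)|$ and $n:=\lfloor H\rfloor$. For a suitable unimodular $w$ we have $\EE|e^{i\psi(Z)}-w|^2=2D$. Since $\PP[Z=k]\gtrsim\gamma/n$ for $|k|\le2n-1$, it follows that
\[
\sum_{|k|\le2n-1}|e^{i\psi(k)}-w|^2\lesssim nD/\gamma .
\]
Let $1\le h,h'\le n$ be integers. By averaging, there is $k\in[-n,-1]$ such that $|e^{i\psi}-w|\lesssim\sqrt{D/\gamma}$ at each of the points $k$, $k+h$, $k+h'$, $k+h+h'$. Taking a second and a first difference of $\psi$, we get
\[
|e^{2ithh'}-1|\lesssim\sqrt{D/\gamma},\qquad|e(\eta h)-1|\lesssim\sqrt{D/\gamma}+\min(1,H^2|t|).
\]
In the first inequality take $h,h'$ to be powers of two whose product is as large as possible subject to $2|t|hh'\le\pi$. This gives $\min(1,H^2|t|)\lesssim\sqrt{D/\gamma}$. In the second take the largest $h\le n$ with $h\|\eta\|\le1/2$. This gives $\min(1,H\|\eta\|)\lesssim\sqrt{D/\gamma}$. Finally, $|\phi|\le e^{-D}$.
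\end{proof}

\begin{lemma}\label{lem:poisson}
Let $1\le q\le\sigma$, $(b,q)=1$ and $t=2\pi b/q+ua$, where $|u|a\le2\pi/(q\sigma)$. Put
\[
X:=q(1+|u|),\qquad\mathfrak g(l):=\frac1q\sum_{n=1}^qe\Big(\frac{-bn^2+ln}q\Big).
\]
Then for $\eta\in\RR$ and $l\in\ZZ$,
\begin{align}
|\phi(t,\eta)|&\lesssim X^{-1/2}\exp\Big(-\frac{c\sigma^2\operatorname{dist}(\eta,q^{-1}\ZZ)^2}{1+u^2}\Big),\label{eq:decay}\\
\big|\phi(t,l/q)-(1+iu)^{-1/2}\mathfrak g(l)\big|&\lesssim X^2\sigma^{-2}.\label{eq:rational}
\end{align}
\end{lemma}

\begin{proof}
Let $z:=a(1+iu)$. Poisson summation gives
\[
\phi(t,\eta)=\frac{\sqrt{\pi/a}}{\vartheta(a)}\,(1+iu)^{-1/2}\sum_{l\in\ZZ}\mathfrak g(l)\exp\Big(-\frac{\pi^2(\eta-l/q)^2}z\Big),
\]
and shows that the first factor lies in $[1-C\sigma^{-2},1]$. The Gauss sums satisfy the standard bound $|\mathfrak g(l)|\le\min(1,\sqrt{2/q})$. Our assumptions imply $X\lesssim\sigma$, and hence
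\[
\operatorname{Re}\frac1z\simeq\frac{\sigma^2}{1+u^2}\simeq\frac{q^2\sigma^2}{X^2}\gtrsim q^2 .
\]
Thus the series converges at least geometrically away from its largest exponential, which proves \eqref{eq:decay}. For $\eta=l/q$, the terms with index other than $l$ contribute $O(e^{-c\sigma^2/X^2})$. This proves \eqref{eq:rational}.
\end{proof}

We split $[-\pi/2,\pi/2]$ into the central arc $\mathfrak M:=\{t:|t|\le\pi/(2H^2)\}$ and its complement $\mathfrak m$. The latter is empty if $\sigma\le1$. If $\sigma>1$, then by Dirichlet's theorem every $t\in\mathfrak m$ has a representation as in Lemma \ref{lem:poisson} with $|b|\le q$. For such $t$ we have $|\phi|\le e^{-c}$ by Lemma \ref{lem:gap}, and $|\phi|\le CX^{-1/2}$ by \eqref{eq:decay}. After decreasing $c$, these combine to $|\phi|\le(2X)^{-c}$. Consequently
\begin{equation}\label{eq:minor}
\sup_\xi|\widehat U_{a,t}(\xi)|\le(2X)^{-cd}\quad(t\in\mathfrak m),\qquad
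\int_{\mathfrak m}\sup_\xi|\widehat U_{a,t}(\xi)|\,dt\lesssim H^{-2}2^{-cd},
\end{equation}
where the second bound holds for $d\ge C$ and follows by summing over $b,q$ and integrating in $u$.

On the central arc we shall compare $U_{a,t}$ with a multiple of $G_a$. Put
\[
V_{a,t}:=U_{a,t}-\phi(t,0)^dG_a .
\]

\begin{lemma}\label{lem:decomp}
Let $\kappa\ge C$ and let $\lambda\in\NN$ satisfy $|\lambda-\nu|\le1/\tau$. Then there are numbers $P\gtrsim\tau$ and $c_\lambda=1+O(e^{-c\kappa})$ such that
\begin{equation}\label{eq:decomp}
A_\lambda=c_\lambda G_a^{[\lambda]}+\frac1{2\pi P}\int_{\mathfrak M}e^{i\lambda t}V_{a,t}^{[\lambda]}\,dt+\frac1{2\pi P}\int_{\mathfrak m}e^{i\lambda t}U_{a,t}^{[\lambda]}\,dt .
\end{equation}
\end{lemma}

\begin{proof}
Let $P:=\sum_{|x|^2=\lambda}g_a(x)$. The kernel of $A_\lambda$ is $P^{-1}g_a(x)\ind{|x|^2=\lambda}$. Since $|x|^2\equiv s(x)\pmod2$, we have
\[
\ind{|x|^2=\lambda}=\frac1{2\pi}\int_{-\pi/2}^{\pi/2}\big(1+(-1)^{\lambda+s(x)}\big)e^{it(\lambda-|x|^2)}\,dt .
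\]
This proves \eqref{eq:decomp} with $c_\lambda:=\mathcal I/(2\pi P)$, where $\mathcal I:=\int_{\mathfrak M}e^{i\lambda t}\phi(t,0)^d\,dt$. It also gives
\[
2\pi P=\int_{-\pi/2}^{\pi/2}e^{i\lambda t}\big(\phi(t,0)^d+(-1)^\lambda\phi(t,\tfrac12)^d\big)\,dt=\mathcal I+O(\tau e^{-c\kappa}),
\]
by Lemma \ref{lem:gap} with $\eta=1/2$ and by \eqref{eq:minor}.

It remains to show that $|\mathcal I|\gtrsim\tau$. Substitute $t=v\tau$. On $\mathfrak M$ we have $|\phi(t,0)|^d\le e^{-cv^2}$ by Lemma \ref{lem:gap}. Taylor's formula and \eqref{eq:moments} give
\[
e^{i\nu t}\phi(t,0)^d=e^{-Bv^2/2}+O\big((|v|^3+v^4)\kappa^{-1/2}\big),\qquad B:=\tau^2d\operatorname{Var}(Z^2)\simeq1 .
\]
Hence $\mathcal I/\tau=\sqrt{2\pi/B}\,\exp(-\tau^2(\lambda-\nu)^2/(2B))+o(1)$, uniformly as $\kappa\to\infty$.
\end{proof}

\subsection{The central arc}

\begin{lemma}\label{lem:central}
Let $2\le\Lambda\le d$ and $v\in\RR$. Consider the operators $V_{a_j,v\tau_j}$ for those $j$ with $\nu_j\ge\Lambda/2$ and $v\tau_j\in\mathfrak M_j$. This family has maximal $\ell^2$ norm $O(\Lambda^{-1/20}e^{-cv^2})$.
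\end{lemma}

\begin{proof}
Let $t=v\tau\in\mathfrak M$. Since $Z$ is symmetric, \eqref{eq:moments} gives
\begin{align*}
|\phi(t,\eta)-\phi(t,0)\phi(0,\eta)|&=\big|\EE\big[(e^{-itZ^2}-\phi(t,0))(\cos(2\pi\eta Z)-1)\big]\big|\\
&\lesssim|t|\,\EE\big[(Z^2+\sigma^2)\min(1,\|\eta\|^2Z^2)\big]\lesssim H^2|t|\,y(\eta).
\end{align*}
By Lemma \ref{lem:gap}, both $\phi(t,\eta)$ and $\phi(t,0)\phi(0,\eta)$ have modulus at most $e^{-cy(\eta)}$. Put $Y:=\sum_iy(\xi_i)$. We replace the factors one at a time and use $y\le1$ to obtain
\begin{equation}\label{eq:telescope}
|\widehat V_{a,t}(\xi)|\lesssim H^2|t|\,Ye^{-cY}\lesssim|v|\kappa^{-1/2}.
\end{equation}
Lemma \ref{lem:gap} also gives $|\widehat V_{a,t}|\le2e^{-cv^2}$. A geometric mean of the two bounds yields
\begin{equation}\label{eq:V1}
|\widehat V_{a,t}(\xi)|\lesssim\kappa^{-1/3}e^{-cv^2}.
\end{equation}
By \eqref{eq:count}, the indices with $\Lambda/2\le\nu_j\le d$ therefore contribute $O(\Lambda^{-1/6}e^{-cv^2})$ to the sum in \eqref{eq:square}.

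Now let $\sigma>1$, so that $\kappa=d$, and let $\Delta:=\max_i\|\xi_i\|$. We may assume $\Delta>0$, since $\widehat V_{a,t}(0)=0$. The first bound in \eqref{eq:telescope} gives $|\widehat V_{a,t}(\xi)|\lesssim d\sigma^2\Delta^2$. Applying \eqref{eq:decay} with $b=0$ and $q=1$ in one coordinate gives $|\widehat V_{a,t}(\xi)|\lesssim e^{-c\sigma^2\Delta^2}$. So
\begin{equation}\label{eq:V2}
|\widehat V_{a,t}(\xi)|\lesssim d\min\big(\sigma\Delta,(\sigma\Delta)^{-1}\big).
\end{equation}
We use \eqref{eq:V1} to the power $39/20$ and \eqref{eq:V2} to the power $1/20$. By \eqref{eq:count}, the indices with $\nu_j>d$ contribute at most
\[
Cd^{-13/20}\,d^{1/20}\,d^{1/2}e^{-cv^2}=Cd^{-1/10}e^{-cv^2}.
\]
Since $\Lambda\le d$, the lemma follows from \eqref{eq:square}.
\end{proof}

\subsection{The remaining arcs}
For $(b,q)=1$ and $u\in\RR$ put $t_j:=2\pi b/q+ua_j$. Let $\mathcal J(b,q,u)$ be the set of $j$ such that $q\le\sigma_j$, $|u|a_j\le2\pi/(q\sigma_j)$ and $t_j\in\mathfrak m_j$.

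\begin{lemma}\label{lem:minor}
For $d\ge C$, the family $(U_{a_j,t_j})_{j\in\mathcal J(b,q,u)}$ has maximal $\ell^2$ norm $O((2X)^{-cd})$, where $X=q(1+|u|)$.
\end{lemma}

\begin{proof}
Assume that the family is not empty. If $q\le2$, then $2\pi b/q\in\pi\ZZ$ is at distance at least $\pi/(2\sigma_j^2)$ from $\mathfrak m_j$. So either $q\ge3$ or $|u|\gtrsim1$. In both cases
\[
|(1+iu)^{-1/2}\mathfrak g(l)|\le(1+u^2)^{-1/4}\min\big(1,\sqrt{2/q}\big)\le(2X)^{-c}.
\]
Given $\xi$, let $l_i:=\lfloor q\xi_i+1/2\rfloor$ and $\Delta:=\max_i|\xi_i-l_i/q|$. Define
\[
\mathfrak n(\xi):=\prod_{i=1}^d(1+iu)^{-1/2}\mathfrak g(l_i),\qquad
E_j(\xi):=\widehat U_{a_j,t_j}(\xi)-\mathfrak n(\xi)\widehat G_{a_j}(q\xi).
\]
In view of \eqref{eq:minor}, with $\varepsilon:=(2X)^{-cd}$ we have $|\mathfrak n|\le\varepsilon$ and $|E_j|\le2\varepsilon$.

The multiplier $\widehat G_a(q\xi)$ acts as $G_a$ on each coset of $q\ZZ^d$, and $\mathfrak n$ does not depend on $j$. By \eqref{eq:gaussmax}, the family with multipliers $\mathfrak n(\xi)\widehat G_{a_j}(q\xi)$ has maximal $\ell^2$ norm at most $2\varepsilon$.

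We have $|\partial_\eta\phi|\le2\pi\sigma$. Together with \eqref{eq:rational} this gives
\[
|E_j(\xi)|\le|\widehat U_{a_j,t_j}(\xi)-\mathfrak n(\xi)|+|1-\widehat G_{a_j}(q\xi)|\lesssim d\big(q\sigma_j\Delta+X^2\sigma_j^{-2}\big).
\]
Next we apply \eqref{eq:decay} to $\phi(t_j,\xi_i)$ and to $\phi(0,q\xi_i)$, in a coordinate where $\Delta$ is attained. This gives $|E_j(\xi)|\lesssim X/(\sigma_j\Delta)$. Hence, by \eqref{eq:count},
\[
\sum_j|E_j(\xi)|^2\lesssim\varepsilon dX^2\sum_{j:\,\sigma_j\ge1}\Big(\min\big(\sigma_j\Delta,(\sigma_j\Delta)^{-1}\big)+\sigma_j^{-2}\Big)\lesssim\varepsilon d^{3/2}X^2 .
\]
We apply \eqref{eq:square} and decrease $c$.
\end{proof}

\subsection{All together: proof of Proposition \ref{prop:large}}
We first record an interpolation step. There is $\theta=\theta(p)\in(0,1]$ with the following property.
\begin{quote}
$(*)$ If a family of linear operators has maximal $\ell^r$ norm at most $2r'$ for every $r\in(1,\infty)$, and maximal $\ell^2$ norm at most $\varepsilon$, then its maximal $\ell^p$ norm is $O_p(\varepsilon^\theta)$.
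\end{quote}
To see this, linearize the supremum and apply the Riesz--Thorin theorem between $2$ and $r$. Here $r=(1+p)/2$ if $p<2$, and $r=2p$ if $p>2$.

The functions $|U_{a,t}f|$ and $|V_{a,t}f|$ are bounded by $2G_a|f|$, and $|(I-T)G_af|\le G_a(|f|+T|f|)$. So by \eqref{eq:gaussmax} all the families below satisfy the first assumption of $(*)$.

Let $\lambda\ge\Lambda$ and $a(\lambda)=a_j$. Then $\nu_j\ge\Lambda/2$, $\kappa_j\ge\Lambda/2$ and $|\lambda-\nu_j|\le1/\tau_j$, so Lemma \ref{lem:decomp} applies. Replacing $c_\lambda$ by $1$ costs $O_p(e^{-c\Lambda})$ in the maximal norm. Since $J$ is an isometry, the superscripts $[\lambda]$ in the two integrals may be dropped at the cost of a factor $2$.

In the integral over $\mathfrak M_j$ we substitute $t=v\tau_j$, use $P\gtrsim\tau_j$, and move the supremum over $j$ inside. By Lemma \ref{lem:central} and $(*)$, its maximal $\ell^p$ norm is
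\[
\lesssim_p\int_\RR\big(\Lambda^{-1/20}e^{-cv^2}\big)^\theta\,dv\lesssim_p\Lambda^{-\theta/20}.
\]
If $\mathfrak m_j\ne\emptyset$, then $a_j/\tau_j\simeq\sqrt d$. Therefore
\[
\frac1{\tau_j}\int_{\mathfrak m_j}|U_{a_j,t}f|\,dt\lesssim\sqrt d\,\sum_{q\ge1}\ \sum_{\substack{|b|\le q\\(b,q)=1}}\ \int_\RR\ \sup_{k\in\mathcal J(b,q,u)}|U_{a_k,t_k}f|\,du .
\]
The right side does not depend on $j$. By Lemma \ref{lem:minor} and $(*)$, its $\ell^p$ norm is
\[
\lesssim_p\sqrt d\,\sum_{q\ge1}q\int_\RR\big(2q(1+|u|)\big)^{-c\theta d}\,du\ \|f\|_p\lesssim\sqrt d\,2^{-c\theta d}\|f\|_p ,
\]
provided that $c\theta d\ge3$. This proves \eqref{eq:large1} with $\delta=\theta/20$.

For \eqref{eq:large2} we note that $\sin^2(\pi\eta)|\phi(0,\eta)|\lesssim\sigma^{-2}y(\eta)$. This is trivial for $\sigma\le1$ and follows from \eqref{eq:decay} for $\sigma\ge1$. By Lemma \ref{lem:gap},
\[
|(1-\widehat T(\xi))\widehat G_a(\xi)|\lesssim(d\sigma^2)^{-1}Ye^{-cY}\lesssim\nu^{-1}.
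\]
By \eqref{eq:count} we have $\sum_{\nu_j\ge\Lambda/2}\nu_j^{-2}\lesssim\Lambda^{-3/2}$. So \eqref{eq:square} and $(*)$ give \eqref{eq:large2}.\qed

\section{Proof of Theorem \ref{thm:parity}: small scales}\label{sec:small}

\subsection{Small spheres and the simple random walk}

\begin{lemma}\label{lem:small}
If $\lambda^2\le d/4$, then the kernel of $A_\lambda-T^\lambda$ has $\ell^1$ norm $O(\lambda^2/d)$. For fixed $\lambda$, the $\ell^1$ norm of the kernel of $M_\lambda-T^\lambda$ tends to $0$ as $d\to\infty$.
\end{lemma}

\begin{proof}
We may assume $\lambda\ge1$. Let $D_\lambda$ be the set of points of $\{-1,0,1\}^d$ with exactly $\lambda$ nonzero coordinates. The kernels of $A_\lambda$ and $T^\lambda$ are probability measures, and both are constant on $D_\lambda$. The walk ends in $D_\lambda$ unless it uses a coordinate twice, which has probability at most $\lambda^2/d$. For $m\ge1$, the number of points on the sphere with exactly $\lambda-m$ nonzero coordinates is at most
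\[
2^\lambda\binom d{\lambda-m}\binom{\lambda-1}m\le|D_\lambda|\Big(\frac{\lambda^2}{d-\lambda}\Big)^m .
\]
So both kernels give mass $1-O(\lambda^2/d)$ to $D_\lambda$, which proves the first claim. For fixed $\lambda$ and large $d$ the sphere has $\simeq_\lambda d^\lambda$ points. Thus the inner spheres form a vanishing fraction of the ball, and the second claim follows.
\end{proof}

\subsection{All together}
Let $\delta$ and $\theta$ be as in Section \ref{sec:large}, let $d$ be large, and put
\[
\Lambda_1:=d^{1/4},\qquad K:=\lfloor\Lambda_1^{\delta/2}\rfloor,\qquad\Lambda_0:=\lfloor K^{\theta/4}\rfloor .
\]
Let $\mathcal R$ be the operator of Proposition \ref{prop:doob} with this $K$ and with $a_*:=a(\Lambda_0)$. By Lemma \ref{lem:gap} its norm is at most $p'+e^{-c\Lambda_0}$.

Fix $\iota\in\{0,1\}$ and put $m:=2K+\iota$. For $\lambda\in2\NN_0+\iota$ define
\[
B_\lambda:=\begin{cases}
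T^\lambda,&\lambda\le m,\\
T^m,&m<\lambda<m+\Lambda_0,\\
T^mG^{[0]}_{a(\lambda-m)},&m+\Lambda_0\le\lambda\le\Lambda_1,\\
T^mG^{[0]}_{a(\lambda)},&\lambda>\Lambda_1 .
\end{cases}
\]
Then $\sup_\lambda|B_\lambda f|\le\mathcal R(T^\iota f)$. It remains to bound the maximal $\ell^p$ norm of $A_\lambda-B_\lambda$.

By Lemma \ref{lem:small}, we may interchange $A_\lambda$ and $T^\lambda$ for all $\lambda\le\Lambda_1$ at a total cost $O(\Lambda_1^3/d)$. This settles the first range.

In the second range $\lambda-m$ is even and $\widehat T$ takes values in $[-1,1]$. Hence $|\widehat T^m-\widehat T^\lambda|\lesssim\Lambda_0/K$. By $(*)$, applied to each $\lambda$ separately, this range costs $O_p(\Lambda_0(\Lambda_0/K)^\theta)$.

In the third range we replace $A_\lambda$ by $T^\lambda=T^{\lambda-m}T^m$, and then by $A_{\lambda-m}T^m$. Now \eqref{eq:large1}, with $\Lambda=\Lambda_0$ and with $T^mf$ in place of $f$, gives the further cost $O_p(\Lambda_0^{-\delta})$.

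In the last range \eqref{eq:large1} lets us replace $A_\lambda$ by $G_{a(\lambda)}^{[\lambda]}$ at the cost $O_p(\Lambda_1^{-\delta})$. Since $TJ=-JT$ and $m\equiv\lambda\pmod2$, we have
\[
G_a^{[\lambda]}-T^mG_a^{[0]}=\big((I-T^m)G_a\big)^{[\lambda]}=\sum_{k=0}^{m-1}\big((I-T)G_aT^k\big)^{[\lambda]}.
\]
By \eqref{eq:large2} this costs $O_p(K\Lambda_1^{-\delta})$.

The total error is therefore
\[
\lesssim_p d^{-1/4}+K^{-\theta/2}+\Lambda_0^{-\delta}+\Lambda_1^{-\delta/2},
\]
which is bounded by a negative power of $d$. This proves Theorem \ref{thm:parity}.\qed

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:gauss}: lower bounds}\label{sec:lower}

\subsection{A preparatory lemma}
For a probability measure $\mu$ on $\ZZ$, a vector $\alpha\in\RR^N$ and a function $F$ on $\TT^N$ we write
\[
\mu_\alpha F(z):=\sum_{k\in\ZZ}\mu(k)F(z-k\alpha),\qquad\hat\mu(\eta):=\sum_{k\in\ZZ}\mu(k)e(-k\eta).
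\]

\begin{lemma}\label{lem:lower}
Let $(\mu^{0,n})_n$ and $(\mu^{1,n})_n$ be sequences of probability measures on $\ZZ$ whose Fourier transforms tend to $0$ at every irrational point. Let $p\in(1,\infty)$ and $\varepsilon\in(0,1)$. Then there are $N,n_0\in\NN$, $\alpha\in\RR^N$ and a trigonometric polynomial $F$ with $\|F\|_{L^p(\TT^N)}=1$ such that $\|F(\cdot\pm\alpha)-F\|_{L^p}\le\varepsilon$ and
\[
\big\|\max_{n\le n_0}|\mu^{\iota,n}_\alpha F|\big\|_{L^p(\TT^N)}\ge p'-\varepsilon,\qquad\iota\in\{0,1\}.
\]
\end{lemma}

\begin{proof}
The constant $p'$ in Hardy's inequality for series is sharp \cite[Theorem 326]{HLP}. So there are $c_1,\dots,c_N\ge0$ with
\[
\sum_{j=1}^N\Big(\frac{c_1+\dots+c_j}j\Big)^p>(p'-\varepsilon)^p\sum_{j=1}^Nc_j^p .
\]
For $0\le j\le N$ let $\Omega_j:=\{z\in[0,1)^N:z_i<(i-1)/i\text{ for all }i>j\}$. These sets increase, and $|\Omega_j|=j/N$. Put $F:=c_j$ on $\Omega_j\setminus\Omega_{j-1}$, and let $\mathcal E_j$ denote integration in $z_1,\dots,z_j$. On $\Omega_j$ we have $\mathcal E_jF=(c_1+\dots+c_j)/j$. Hence
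\begin{equation}\label{eq:hardy}
\big\|\max_{1\le j\le N}|\mathcal E_jF|\big\|_{L^p}>(p'-\varepsilon)\|F\|_{L^p}.
\end{equation}
By approximation, \eqref{eq:hardy} also holds for a trigonometric polynomial $F$ of norm $1$. Let its frequencies lie in $[-L,L]^N$.

Given $\varepsilon'>0$, we claim that there are $\alpha$ with $|\alpha|<\varepsilon'$ and indices $n(j,\iota)$ such that
\begin{equation}\label{eq:choice}
\big|\widehat{\mu^{\iota,n(j,\iota)}}(k\cdot\alpha)-\ind{k_1=\dots=k_j=0}\big|<\varepsilon',\qquad k\in\ZZ^N\cap[-L,L]^N,
\end{equation}
for all $1\le j\le N$ and $\iota\in\{0,1\}$. Suppose that small $\alpha_1,\dots,\alpha_j$ have been chosen so that $1,\alpha_1,\dots,\alpha_j$ are linearly independent over $\mathbb Q$. At the point $\alpha=(\alpha_1,\dots,\alpha_j,0,\dots,0)$, the number $k\cdot\alpha$ is zero if $k_1=\dots=k_j=0$, and is irrational otherwise. So \eqref{eq:choice} holds at this point, for this $j$, once $n(j,\iota)$ is large. The conditions are open in $\alpha$. Hence $\alpha_{j+1}$ can be taken so small that all those obtained so far persist. This proves the claim.

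As $\varepsilon'\to0$, \eqref{eq:choice} gives $\mu_\alpha^{\iota,n(j,\iota)}F\to\mathcal E_jF$ uniformly, and also $F(\cdot\pm\alpha)\to F$. The lemma now follows from \eqref{eq:hardy}.
\end{proof}

\subsection{All together}
Consider finitely many probability kernels $r^i$ on $\ZZ^d$, and let $\mu^i$ be the image of $r^i$ under the map $s$. Let $\mathcal N$ be the maximal $\ell^p$ norm of the corresponding operators, and let $F$ be continuous with $\|F\|_{L^p}=1$. For $f_z(x):=F(z+s(x)\alpha)$ we have $r^i*f_z(x)=\mu^i_\alpha F(z+s(x)\alpha)$. We restrict $f_z$ to the cube $[-R,R]^d$, integrate the $p$-th power of the maximal inequality over $z\in\TT^N$, and let $R\to\infty$. This gives
\begin{equation}\label{eq:tr1}
\mathcal N\ge\big\|\max_i|\mu^i_\alpha F|\big\|_{L^p}.
\end{equation}

Suppose in addition that each $r^i$ is supported where $s(x)\equiv\iota_i\pmod2$. We then use $f_z(x)\ind{s(x)\text{ even}}$ in place of $f_z$. Its convolution with $r^i$ is still $\mu^i_\alpha F(z+s(x)\alpha)$ at the points with $s(x)\equiv\iota_i$. Each parity class has density $1/2$, so the same argument gives
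\begin{equation}\label{eq:tr2}
\mathcal N^p\ge\sum_{\iota\in\{0,1\}}\big\|\max_{i:\,\iota_i=\iota}|\mu^i_\alpha F|\big\|_{L^p}^p .
\end{equation}

\emph{Gaussians.} By \eqref{eq:decay}, $\widehat G_a(\eta,\dots,\eta)\to0$ as $a\to0$ for $\eta\notin\ZZ$. Lemma \ref{lem:lower} and \eqref{eq:tr1} show that the norm in Theorem \ref{thm:gauss} is at least $p'$. Together with \eqref{eq:gaussmax} this proves that theorem.

\emph{Spheres.} For fixed $d\ge5$ and irrational $\eta$ we have $\widehat A_\lambda(\eta,\dots,\eta)\to0$ as $\lambda\to\infty$. This is due to Magyar \cite{Mag}; it also follows from the asymptotic formula \cite[Theorem 3.1]{MSzW} by dominated convergence. We apply Lemma \ref{lem:lower} to the images of the kernels of $A_{2n}$ and $A_{2n+1}$. Then \eqref{eq:tr2} gives $\mathcal C(p,\sqrt\NN,S^{d-1})^p\ge2(p'-\varepsilon)^p$.

For dyadic radii we take both sequences from $A_{4^n}$, $n\ge1$. The odd term in \eqref{eq:tr2} now comes from $A_1$. It is at least $(1-\varepsilon)^p$, because $\|F(\cdot\pm\alpha)-F\|_{L^p}\le\varepsilon$. Thus $\mathcal C(p,\mathbb D_{\ge1},S^{d-1})^p\ge(p'-\varepsilon)^p+(1-\varepsilon)^p$.

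\emph{Balls.} The image of the kernel of $T^\lambda$ has Fourier transform $\cos^\lambda(2\pi\eta)$, which does not depend on $d$. Lemma \ref{lem:lower} and \eqref{eq:tr2} therefore provide $n_0$, independent of $d$, such that $(T^\lambda)_{\lambda\le2n_0+1}$ has maximal $\ell^p$ norm at least $2^{1/p}(p'-\varepsilon)$. By Lemma \ref{lem:small},
\[
\liminf_{d\to\infty}\mathcal C(p,\RR_+,B^2(d))\ge2^{1/p}(p'-\varepsilon).
\]

Letting $\varepsilon\to0$ and recalling Theorem \ref{thm:parity}, we obtain Theorem \ref{thm:main}.\qed

\section{Proof of Theorem \ref{thm:sampling}: the sampling principle}\label{sec:sampling}

We construct exponentially many frequencies that form a coset of a subgroup of $\TT^d$, but satisfy no short additive relation in $\RR^d$. On $\RR^d$ they behave like the $\Lambda(2h)$ sets of Rudin \cite{Rud}. On $\ZZ^d$ they behave like all the characters of a finite group.

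\subsection{The frequencies}

\begin{lemma}\label{lem:code}
Let $h\ge2$ and $1\le k\le d/(8h^3)$ be integers. There are $\alpha_1,\dots,\alpha_d\in\FF_2^k$ for which the points
\[
\xi_n:=\tfrac14\big((-1)^{n\cdot\alpha_1},\dots,(-1)^{n\cdot\alpha_d}\big)\in\RR^d,\qquad n\in\FF_2^k,
\]
have the following property: the sum $\xi_{n_1}+\dots+\xi_{n_h}$ determines $n_1,\dots,n_h$ up to order.
\end{lemma}

\begin{proof}
Choose the $\alpha_i$ independently and uniformly. Given two $h$-tuples that are not rearrangements of each other, put
\[
\Phi(\alpha):=\sum_{l=1}^h\big((-1)^{n_l\cdot\alpha}-(-1)^{n_l'\cdot\alpha}\big).
\]
Then $|\Phi|\le2h$, and the mean of $\Phi^2$ is at least $1$ by Parseval's identity. So $\Phi\ne0$ with probability at least $1/(4h^2)$. The two sums therefore coincide with probability at most $e^{-d/(4h^2)}$. There are at most $2^{2hk}<e^{d/(4h^2)}$ pairs of tuples.
\end{proof}

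Let $k$ be the largest even integer allowed by the lemma, and put $N:=2^k$. Thus $N\ge e^{cd/h^3}$ for large $d$. The points $\xi_n$ are distinct, so the homomorphism $\varpi(x):=\sum_ix_i\alpha_i$ maps $\ZZ^d$ onto $\FF_2^k$. We have
\begin{equation}\label{eq:char}
e(\xi_n\cdot x)=e(s(x)/4)\,(-1)^{n\cdot\varpi(x)},\qquad x\in\ZZ^d .
\end{equation}

Let $0<\epsilon\le1/(4h)$. Choose a Schwartz function $w\ge0$ on $\RR^d$ with integral $1$, whose Fourier transform $\psi$ belongs to $C_c^\infty((-\epsilon,\epsilon)^d)$. For signs $\varepsilon_n=\pm1$ we consider
\begin{equation}\label{eq:mult}
m(\xi):=\sum_n\varepsilon_n\psi(\xi-\xi_n).
\end{equation}
Then $m\in C_c^\infty((-1/2,1/2)^d)$, $|m|\le1$ and $m(\xi_n)=\varepsilon_n$. For a Schwartz function $f$ we have
\[
T_mf=\sum_n\varepsilon_nf_n,\qquad f_n(x):=\int_{\RR^d}w(y)e(\xi_n\cdot y)f(x-y)\,dy .
\]
The kernel of $T_m^{\rm dis}$ is summable. After truncation to large cubes, its norm can therefore be tested on periodic functions, with sums replaced by mean values.

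\subsection{Scalar multipliers}
By duality we may assume $p>2$. Fix an integer $h\ge2$ with $2h\ge p$. Distinct $h$-fold sums of the $\xi_n$ differ by at least $1/2$ in some coordinate. So the products $f_{n_1}\cdots f_{n_h}$ corresponding to different multisets have disjoint spectra. Expanding $(T_mf)^h$, we get
\[
\int_{\RR^d}|T_mf|^{2h}\le h!\int_{\RR^d}\Big(\sum_n|f_n|^2\Big)^h .
\]
The functions $e(\xi_n\cdot y)$ are orthonormal in $L^2(w\,dy)$, since $\psi(\xi_n-\xi_{n'})=0$ for $n\ne n'$. Bessel's inequality gives $\sum_n|f_n|^2\le w*|f|^2$. Hence $\|T_m\|_{L^{2h}\to L^{2h}}\le\sqrt h$. Interpolating with $L^2$, we obtain $\|T_m\|_{L^p\to L^p}\le\sqrt h$ for every choice of signs.

Now take $\varepsilon_n:=(-1)^{Q(n)}$, where $Q(z):=z_1z_2+z_3z_4+\dots+z_{k-1}z_k$. Then $|\sum_n\varepsilon_n(-1)^{n\cdot z}|=\sqrt N$ for all $z\in\FF_2^k$. By \eqref{eq:char}, the periodic function $f(x):=\sum_n\varepsilon_ne(\xi_n\cdot x)$ satisfies
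\[
|f(x)|=\sqrt N,\qquad|T_m^{\rm dis}f(x)|=\Big|\sum_ne(\xi_n\cdot x)\Big|=N\ind{\varpi(x)=0}.
\]
The kernel of $\varpi$ has density $1/N$. Therefore $\mathcal S(p,d)\ge N^{1/2-1/p}/\sqrt h$, which is exponential in $d$.

\subsection{Maximal functions on $\ell^2$}
Take $h=2$. For $z\in\FF_2^k$ let $m_z$ be the multiplier \eqref{eq:mult} with $\varepsilon_n:=(-1)^{n\cdot z}$. The periodic function $f(x):=\sum_ne(\xi_n\cdot x)$ has mean square $N$, and $|T^{\rm dis}_{m_z}f(x)|=N\ind{\varpi(x)=z}$. Thus $\max_z|T^{\rm dis}_{m_z}f|=N$ everywhere, and the discrete maximal norm is at least $\sqrt N$.

On $\RR^d$, let $y\in[0,2]^d$. The spectrum of $f_n$ lies within $\epsilon$ of $\xi_n$ in each coordinate, so
\[
\|f_n(\cdot+y)-e(\xi_n\cdot y)f_n\|_{L^2}\lesssim d\epsilon\|f\|_{L^2}.
\]
Hence $T_{m_z}f(x+y)$ may be replaced by
\[
P_z(x,y):=\sum_n(-1)^{n\cdot z}e(\xi_n\cdot y)f_n(x),
\]
with an error whose maximum over $z$ has $L^2(dx)$ norm $O(Nd\epsilon\|f\|_{L^2})$. By Lemma \ref{lem:code}, the mean of $|P_z(x,y)|^4$ over $y\in[0,2]^d$ is at most $2(\sum_n|f_n(x)|^2)^2$. Since $\max_z|P_z|^2\le(\sum_z|P_z|^4)^{1/2}$, the mean of $\max_z|P_z(x,y)|^2$ is at most $\sqrt{2N}\sum_n|f_n(x)|^2$. We integrate in $x$ and use $\sum_n\|f_n\|_{L^2}^2\le\|f\|_{L^2}^2$ to get
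\[
\big\|\max_z|T_{m_z}f|\big\|_{L^2}\le\big((2N)^{1/4}+O(Nd\epsilon)\big)\|f\|_{L^2}.
\]
Letting $\epsilon\to0$ gives $\mathcal S_{\max}(d)\ge(N/2)^{1/4}$. This completes the proof of Theorem \ref{thm:sampling}.\qed

\end{document}
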